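\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\fm}{{\mathfrak m}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{voi}[thm]{}

\begin{document}
\title[Logarithmic equiresolution]{Logarithmic equiresolution and universal semistable reduction}
\author{Claude}
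\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Hironaka's theorem \cite{Hir} resolves the singularities of a single variety of characteristic zero, and its algorithmic versions do so by a definite rule. Given a family $X\to S$, one may ask whether the resolutions of the fibers fit together. For reduced $S$ this problem of {\it equiresolution} was studied by Encinas, Nobile and Villamayor \cite{ENV}, who derived from it a stratification of the Hilbert scheme. Hilbert schemes need not be reduced, however, and Nobile \cite{No} extended the notion to families over Artin rings by imposing one condition for each step of an algorithm. He proposed to study the resulting functors and their applications to moduli.

Most families are not equisolvable, and a stratification does not say what becomes of the resolution at the border of a stratum. That is the subject of {\it semistable reduction}, where the base is modified and the fibers are allowed to break. It was established over curves in \cite{KKMS}, and over bases of any dimension in \cite{AK} and \cite{ALT}, by methods that involve choices. The strongest results known to us are those of Abramovich, Temkin and W{\l}odarczyk. In \cite{ATW1} they resolve a morphism canonically, once a sufficiently fine modification of the base has been chosen. In \cite{ATW2} they show that, for proper morphisms, this modification can be made functorial for regular base changes. The base in these works is logarithmically regular, or is first made so, which removes its singularities and its nilpotents. Over $k[\pi]/(\pi^n)$ a weaker kind of resolution was obtained in \cite{MT}.

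In this paper we show that the two problems have a common solution. If Nobile's conditions are formulated for logarithmic bases, they define a moduli problem which is {\it proper}. Its interior is the equiresolution stratification, and along its boundary one finds semistable degenerations.

We call a logarithmic scheme {\it nondegenerate} if its monomials are non-zero divisors. Every scheme with the trivial logarithmic structure is nondegenerate. A morphism is {\it weakly semistable} if it is logarithmically smooth and saturated, hence flat with reduced fibers. It is {\it semistable} if, moreover, it is locally given by equations $t_j=\prod_{i\in I_j}u_i$ with disjoint sets $I_j$. Logarithmic equiresolutions are defined in \ref{D:eq} and \ref{V:loc}.

\begin{thm}\label{T:eq}
Let $X\to S$ be a proper morphism of noetherian $\bQ$-schemes. The functor which sends a nondegenerate logarithmic scheme $T$ over $S$ to the set of logarithmic equiresolutions of $X_T$ is represented by a nondegenerate logarithmic Deligne--Mumford stack $S^{\eq}$, proper over $S$. Moreover:

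(i) The dense open part of $S^{\eq}$ where the logarithmic structure is trivial maps to $S$ by a monomorphism which is bijective on points. The morphism $S^{\eq}\to S$ is an isomorphism over any open set over which $X$ is smooth of pure relative dimension.

(ii) If $X$ is flat with geometrically reduced fibers of pure dimension $d$, there are a canonical proper weakly semistable family of Deligne--Mumford stacks $X^\natural\to S^{\eq}$ and a morphism $X^\natural\to X\times_SS^{\eq}$. The latter is an isomorphism over the smooth locus of $X/S$, and is birational on the fibers over the open part in (i).
\end{thm}

The universal property gives semistable reduction in the following form.

\begin{thm}\label{T:ss}
Let $S$ be a locally noetherian scheme or algebraic stack over $\bQ$, let $X\to S$ be proper and representable, and let $U\subset S$ be an open set over which $X$ is smooth of pure relative dimension $d$. To these data one can attach canonically a morphism $S'\to S$ and a morphism $X'\to X\times_SS'$, with logarithmic structures on $S'$ and $X'$ trivial over $U$, such that:

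(i) $S'\to S$ is proper, of Deligne--Mumford type, and an isomorphism over $U$, and $U$ is schematically dense in $S'$.

(ii) $X'\to S'$ is proper, representable and weakly semistable, and $X'\to X\times_SS'$ is an isomorphism over the locus where $X/S$ is smooth of relative dimension $d$.

(iii) For every morphism $S_1\to S$ from a locally noetherian $S_1$, the stack $S_1'$ attached to $X\times_SS_1$ and $U_1=U\times_SS_1$ is the schematic closure of $U_1$ in $S'\times_SS_1$, and $X_1'$ is the pull-back of $X'$.

The same holds with ``semistable'' in place of ``weakly semistable'' if $X'\to S'$ is allowed to be of Deligne--Mumford type.
\end{thm}

This goes beyond \cite{ATW1} and \cite{ATW2} in three respects. The base may be singular, non-reduced or non-excellent, and $U$ is never touched. The modification of the base commutes with all base changes, up to strict transform; for instance, the canonical models of all one-parameter subfamilies meeting $U$ come from the single family $X'$. Finally, the construction is governed by a moduli problem, which also covers families with singular general fiber. The first point is essential for moduli spaces, whose interiors can be arbitrarily singular \cite{V}.

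\begin{cor}\label{C:hilb}
(a) The Hilbert scheme of smooth subvarieties of ${\mathbf P}^m_{\bQ}$ of pure dimension with a given Hilbert polynomial, with its scheme structure, is open and schematically dense in a canonical proper Deligne--Mumford stack with an action of $\mathrm{PGL}_{m+1}$. Its universal family extends equivariantly to a proper representable weakly semistable family mapping to ${\mathbf P}^m$.

(b) The moduli stack of canonically polarized manifolds of given dimension and volume has a canonical compactification by a proper Deligne--Mumford stack, over which its universal family extends to a proper representable weakly semistable family.
\end{cor}

Let us explain the method. We use weighted blowings-up instead of the algorithm of \cite{No}. The weighted invariant and centers are those of \cite{ATW3} and \cite{McQ}, in the logarithmic form of \cite{Q}, and we blow up through extended Rees algebras as in \cite{W}. We develop this theory from the beginning, since it is needed over arbitrary bases. As in \cite{ATW1} and \cite{ATW2}, a relative center is generated by coordinates and by an ideal stable under logarithmic derivations, and the base must be changed to make this ideal monomial. The new point is that the ideal is described by finitely many {\it coefficient ideals} of the base, whose formation commutes with every base change. Requiring each of them to be zero or the unit ideal is a condition of the kind imposed in \cite{No}. Requiring each to be zero or monomial is a proper moduli problem. No resolution of the base is used. The step which keeps the fibers reduced is a version of Molcho's construction \cite{Mo}. The final steps adapt the torific ideals of \cite{AdJ} (see also \cite{Be}, \cite{ATW4}) and barycentric subdivisions in the manner of \cite{AK}. Unlike \cite{ATW1}, we treat only proper families, and we make no projectivity statement.

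Section \ref{S:BN} fixes the terminology. The canonical center is constructed in section \ref{S:CC}, and sections \ref{S:MC} and \ref{S:CI} treat one step of the algorithm. Equiresolution of ideals is discussed in section \ref{S:LE}. Theorem \ref{T:eq} is proved in section \ref{S:FV}, and Theorem \ref{T:ss} in section \ref{S:SS}. An appendix contains two lemmas on weakly semistable morphisms.

\section{Basic notions}\label{S:BN}

\begin{voi}\label{V:term}
{\it Terminology.} Schemes and stacks are locally noetherian and defined over $\bQ$. Logarithmic structures $\cM$ are fine and saturated, on the \'etale site; our reference is \cite{Og}. A {\it log stack} is a Deligne--Mumford stack with such a structure. Points are geometric points, neighborhoods are \'etale, and local rings are strictly henselian. We write $\oM=\cM/\cO^*$ additively, $u^q$ for a monomial lifting $q$, and $q\le q'$ if $q'-q\in\oM$. For a monoid $P$ we put $\bA_P=\Spec\bQ[P]$ and $\sigma_P=\Hom(P,{\mathbf R}_{\ge0})$.

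The open part of a log stack $S$ where $\oM=0$ is denoted by $S^\circ$. Its schematic closure is the {\it nondegenerate part} of $S$; every morphism from a nondegenerate log scheme to $S$ factors through it. All functors will be defined on nondegenerate noetherian log schemes. A nondegenerate log stack representing such a functor is unique, so representability may be checked locally on the base.

Let $p_1,\dots,p_r$ be sections of $\oM_S^{\gp}$ and let $e\ge1$. Consider the following condition on $T\to S$: at each point of $T$ one of the $p_i$ is the largest, and it is divisible by $e$. This condition is represented by a logarithmic blowing-up followed by a root construction. The resulting log stack is proper over $S$ and isomorphic to $S$ over $S^\circ$.
\end{voi}

\begin{voi}\label{V:mon}
{\it Saturated homomorphisms.} Let $P\subset Q$ be fine saturated monoids such that $P$ is sharp, $Q^{\gp}$ and $\Gamma=Q^{\gp}/P^{\gp}$ are torsion free, and $\sigma_Q\to\sigma_P$ is onto. For $v\in\sigma_P$ let $\Pi_v\subset\sigma_Q$ be the polyhedron lying over $v$. For $q\in Q$ let $h_q(v)$ be the minimum of $q$ on $\Pi_v$. By linear programming duality, $h_q$ is the maximum of finitely many elements of $P^{\gp}\otimes\bQ$.

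Let $\Lambda$ be the image of $Q$ in $\Gamma$. Recall (\cite{Ts}, \cite[I.4]{Og}) that $P\to Q$ is saturated if and only if there are $e_\alpha\in Q$ lying over the elements $\alpha\in\Lambda$ such that
$$Q=\coprod_{\alpha\in\Lambda}(e_\alpha+P),\qquad e_{n\alpha}=ne_\alpha\quad(n\ge0).$$
Equivalently, $h_q\in P$ for all $q$. The $e_\alpha$ are then the elements $q$ with $h_q=0$, and we call them {\it minimal}. We define $\psi(\alpha,\beta)\in P$ by $e_\alpha+e_\beta=e_{\alpha+\beta}+\psi(\alpha,\beta)$. Saturated homomorphisms are stable under pushout and localization, and for them every face of $\sigma_Q$ maps onto a face of $\sigma_P$.
\end{voi}

\begin{lem}\label{L:fin}
(a) There is a finite set $\Sigma\subset Q$ with the following property. Let $P\to P_1$ be a homomorphism to a sharp fine saturated monoid, and let $Q_1$ be the saturated pushout. Then $P_1\to Q_1$ is saturated if and only if $h_q$ pulls back to an element of $P_1$ for all $q\in\Sigma$.

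(b) If $P\to Q$ is saturated and $\beta$ is fixed, $\psi(\alpha,\beta)$ takes only finitely many values.
\end{lem}

\begin{proof}
(a) We have $\sigma_{Q_1}=\sigma_Q\times_{\sigma_P}\sigma_{P_1}$. An element of $Q_1$ is nonnegative on $\Pi_0$, so it differs from an element of $Q$ by one of $P_1^{\gp}$. Hence $P_1\to Q_1$ is saturated if and only if all $h_q$, $q\in Q$, pull back into $P_1$. The polyhedra $\Pi_v$ have only finitely many normal fans, and $q\mapsto h_q$ is additive on each cone of their common refinement. Take for $\Sigma$ generators of the intersections of $Q$ with these cones.

(b) Fix $v$ in the interior of $\sigma_P$. The function $e_\alpha$ vanishes at some vertex of $\Pi_v$. So $\psi(\alpha,\beta)(v)=h_{e_\alpha+e_\beta}(v)$ is at most the maximum of $e_\beta$ on the vertices. Only finitely many elements of $P$ satisfy this bound.
\end{proof}

\begin{voi}\label{V:ws}
{\it Weakly semistable morphisms.} Let $Y\to T$ be weakly semistable, let $y\in Y$ lie over $t$, and put $P=\oM_t$, $Q=\oM_y$. Then $P\to Q$ is as in \ref{V:mon} and is saturated. Compatible liftings of $P$ and $Q$ to monomials define, on neighborhoods $\Spec A$ of $t$ and $V$ of $y$, a strict smooth morphism
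$$V\to M_Q=\Spec A[Q],\qquad A[Q]:=A\otimes_{\bQ[P]}\bQ[Q]=\bigoplus_{\alpha\in\Lambda}A\,u^{e_\alpha}.$$
We call this a {\it chart at} $y$. The $\Gamma$-grading gives an action of the torus $G=\Hom(\Gamma,\bG_m)$ on $M_Q$. Multiplication by a monomial acts on each graded piece through a monomial of $A$. Therefore $Y$ is nondegenerate if $T$ is. Weak semistability is stable under base change, and the base change is the usual fiber product.

A {\it derivation} will always mean a logarithmic derivation of $Y$ over $T$. Derivations form a locally free module, whose rank is the relative dimension. If $z_1,z_2,\dots$ are \'etale coordinates over $M_Q$, a basis consists of the $\partial/\partial z_i$ and of derivations $\theta$ given by a basis of $\Hom(\Gamma,\bZ)$, with $\theta z_i=0$ and $\theta u^q=\theta(q)u^q$. Functions $x_1,\dots,x_k$ are {\it independent} at $y$ if their logarithmic differentials $dx_i$ are linearly independent at $y$. The $\theta$ map $\cO_y$ into $\fm_y$, so independent functions are part of a system of \'etale coordinates over $M_Q$. In particular $V(x_1,\dots,x_k)$ is weakly semistable over $T$ near $y$.

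An {\it object} over $T$ is a pair $(Y,I)$, where $Y\to T$ is a weakly semistable morphism of log stacks, of constant relative dimension, and $I$ is an ideal with $V(I)$ proper over $T$.
\end{voi}

\section{The canonical center}\label{S:CC}

In this section $(Y,I)$ is an object over a noetherian log stack $T$.

\begin{voi}
{\it Filtrations and centers.} A {\it filtration} is a decreasing family of ideals $F^\lambda$, $\lambda\in\bQ$, with $F^\lambda=(1)$ for $\lambda\le0$ and $F^\lambda F^\mu\subset F^{\lambda+\mu}$. It is {\it centered} at $y$ if $F^\lambda\subset\fm_y$ for all $\lambda>0$. If it is not, then all $F^\lambda$ are the unit ideal at $y$. A derivation $\delta$ has {\it loss} $\le v$ if $\delta F^\lambda\subset F^{\lambda-v}$ for all $\lambda$.

A {\it weight} is a sequence $w=(w_1\ge\dots\ge w_k>0)$ of rational numbers, $k\ge0$. We put $w_i=0$ for $i>k$, and order weights lexicographically. The least common denominator of the $w_i$ is denoted by $N$. Given functions $x_1,\dots,x_k$, a derivation has {\it level} $i$ (for $1\le i\le k+1$) if it kills $x_1,\dots,x_{i-1}$.

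A {\it center of type} $w$ at $y$ is a centered filtration $F$ of $\cO_y$ for which there are independent $x_i\in F^{w_i}$, $1\le i\le k$, such that every derivation of level $i$ has loss $\le w_i$, for $1\le i\le k+1$.
\end{voi}

\begin{lem}\label{L:ex}
Let $F$ be a center of type $w$, and let $z_i\in F^{w_i}$, $1\le i\le j\le k$, be independent. Then every derivation killing $z_1,\dots,z_j$ has loss $\le w_{j+1}$.
\end{lem}

\begin{proof}
Put $v=w_{j+1}$ and let $p\le j$ be the number of $w_i$ exceeding $v$. Choose derivations $\partial_i$ with $\partial_ix_l=\delta_{il}$; then $\partial_i$ has loss $\le w_i$. Any derivation can be written $\delta=\sum_{i\le p}\delta(x_i)\partial_i+\delta'$, where $\delta'$ has level $p+1$, hence loss $\le v$. For $l\le p$ we have $\delta'z_l\in F^{w_l-v}\subset\fm_y$. As the $z_l$ are independent, the matrix $(\partial_iz_l)_{i,l\le p}$ is invertible. Its $(i,l)$ entry is in $F^{w_l-w_i}$. By Cramer's rule, the $(l,i)$ entry of its inverse is in $F^{w_i-w_l}$. If $\delta$ kills the $z_l$, then $\sum_{i\le p}\delta(x_i)\partial_iz_l\in F^{w_l-v}$ for $l\le p$. Hence $\delta(x_i)\in F^{w_i-v}$, and $\delta$ has loss $\le v$.
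\end{proof}

\begin{voi}
{\it Chains.} Fix $w$ and $x_1,\dots,x_k$. A {\it word} is an expression $\delta_1\cdots\delta_rf$, where $f\in I$ and each letter $\delta_m$ is a derivation with an assigned level $i_m$. Its {\it degree} is $1-\sum w_{i_m}$. We say that $x_1,\dots,x_k$ is a {\it $w$-chain} for $I$ on $V$ if, for each $j$:

(1) $x_j$ is a word of degree $w_j$ with letters of level $\le j$;

(2) there is a derivation $\delta$ of level $j$ such that $\delta x_j$ is a unit.

The $x_j$ are then independent on $V$. Let $J$ be the filtration generated by all words, each placed in its degree. By the Leibniz rule it is the smallest filtration such that $I\subset J^1$ and every derivation of level $i$ has loss $\le w_i$. It is generated by finitely many elements, of degrees in $\{1/N,2/N,\dots,1\}$. At any point where $J$ is centered, it is a center of type $w$.
\end{voi}

\begin{pro}\label{P:chain}
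(a) Suppose that $I$ has a $w$-chain near $y$, and let $F$ be a center of type $w'$ at $y$ with $I\subset F^1$. Then $w'\ge w$. If $w'=w$, then $J\subset F$.

(b) If $y\in V(I)$, then $I$ has a chain near $y$ whose filtration $J$ is centered at $y$.
\end{pro}

\begin{proof}
(a) Let $j\le k$, and suppose that $w'_i=w_i$ and $x_i\in F^{w_i}$ for $i<j$. By Lemma \ref{L:ex}, derivations of level $i\le j$ have loss $\le w'_i$ on $F$. The unit $\delta x_j$ is a word of degree $0$ with $r\ge1$ letters of level $j$. So it lies in $F^{r(w_j-w'_j)}$, and therefore $w'_j\ge w_j$. If equality holds, then $x_j\in F^{w_j}$ and we continue. This proves $w'\ge w$. If $w'=w$, Lemma \ref{L:ex} applies to all levels, and $J\subset F$.

(b) Suppose we have a $(w_1,\dots,w_j)$-chain such that all words of positive degree with letters of level $\le j$ vanish at $y$. For $j=0$ this says that $y\in V(I)$. Consider the words that do not vanish at $y$, have $r\ge1$ letters of level $j+1$, and whose remaining letters, of level $\le j$, have total weight $b<1$. If there are none, $J$ is centered and we are done.

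Otherwise let $w_{j+1}$ be the maximum of the numbers $(1-b)/r$. It exists because $b$ takes finitely many values. If $j\ge1$, a derivation of level $j+1$ also has level $j$, so $b+rw_j\ge1$; thus $w_{j+1}\le w_j$. With this weight, all words of positive degree with letters of level $\le j+1$ vanish at $y$. Moreover, some word of degree $0$ with a letter $\delta$ of level $j+1$ does not vanish. The bracket of $\delta$ with a derivation of level $i\le j+1$ has level $i$. So moving $\delta$ to the left changes the word by words of degree $w_{j+1}>0$, which vanish at $y$. We obtain a unit of the form $\delta x_{j+1}$, and this extends the chain. The process stops, because the $x_i$ are independent.
\end{proof}

\begin{voi}\label{V:inv}
{\it The invariant.} For $y\in V(I)$, let $\inv_y(I)$ be the least type of a center $F$ at $y$ with $I\subset F^1$. It exists by Proposition \ref{P:chain}. Smaller weights mean worse singularities. The following facts are consequences of the same proposition.

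(i) If $I$ has a $w$-chain on $V$, then $\inv\ge w$ on $V\cap V(I)$, with equality exactly where $J$ is centered. At such points $J$ is the smallest center of type $w$ containing $I$ in degree $1$, so it does not depend on the chain.

(ii) Since $V(I)$ is quasi-compact, $\inv$ has a least value if $V(I)\neq\emptyset$. Let $w$ be a weight with $\inv\ge w$ everywhere. By (i), the set $W$ where $\inv=w$ is closed. The local filtrations $J$ glue with the trivial filtration outside $W$. We call the result the {\it canonical center} of weight $w$. The set $W$ is the support of $V(J^{1/N})$.

(iii) Chains pull back to chains under any base change $T_1\to T$, and locally under any strict smooth morphism $Y_1\to Y$. The derivations of level $i$ upstairs are generated by the lifted ones and, in the second case, by those killing $\cO_Y$. Hence $J$ pulls back to the new $J$. Thus $\inv$, $W$ and $J$ commute with these operations.

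(iv) In a chain, $w_j=(1-b)/r$, where $r$ is a positive integer and $b$ lies in a finite set determined by $w_1,\dots,w_{j-1}$. These numbers accumulate only at $0$, and $k$ is at most the relative dimension. So, in a given relative dimension, every strictly increasing sequence of invariants is finite.
\end{voi}

\section{Monomial centers and their transforms}\label{S:MC}

From now on $T$ is nondegenerate, and $Y\to T$ is weakly semistable.

\begin{Def}\label{D:mc}
A {\it monomial center} of type $w$ consists of a filtration $J$ of $\cO_Y$ by coherent ideals and of subsheaves of ideals $K^\lambda\subset\oM_Y$, for $\lambda=1/N,\dots,1$, with the following properties. The stack $W=V(J^{1/N})$ is proper over $T$, and outside $W$ all $J^\lambda$ and $K^\lambda$ are unit ideals. Near each point of $W$ there are independent $x_1,\dots,x_k$ and finitely many sections $q$ of the $K^\lambda$ such that:

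(1) these sections generate the $K^\lambda$ at all points of $Z=V(x_1,\dots,x_k)$;

(2) $J$ is generated by the $x_i$ in degree $w_i$ and the $u^q$ in degree $\lambda$.

We allow $K^\lambda$ to be empty at points of $W$. The {\it Rees monoid} $Q'_y$ is the saturation, in $\oM_y\oplus\bZ\varepsilon$, of the monoid generated by $\oM_y$, $\varepsilon$, and the elements $q-n\varepsilon$ with $q\in K_y^{n/N}$. If $y$ lies over $t$, the homomorphism $\oM_t\to Q'_y$ is as in \ref{V:mon}. The center is {\it saturated} if all these homomorphisms are saturated. Outside $W$ this is automatic.
\end{Def}

Monomial centers pull back under any morphism $T_1\to T$ of nondegenerate log stacks.

\begin{lem}\label{L:sat}
The morphisms $T_1\to T$ over which a given monomial center becomes saturated are represented by a nondegenerate log stack, proper over $T$ and isomorphic to $T$ over $T^\circ$.
\end{lem}

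\begin{proof}
We work near $t\in T$. As $W$ is proper, we may cover it by finitely many charts at points over $t$, as in \ref{D:mc}, such that each $Z$ satisfies Lemma \ref{L:small}. Consider one of them, with monoids $P\subset Q\subset Q'$. Let $t_1\in T_1$, put $P_1=\oM_{t_1}$, and let $Q_1\subset Q_1'$ be the saturated pushouts. If $z\in Z$ lies over $t_1$, then $\oM_z=Q_1/F$ for a face $F$. By (1) of \ref{D:mc}, $Q'_z$ is obtained from $Q_1'$ by inverting $F$ and dividing by $F^{\gp}$. By Lemma \ref{L:small}, the face $F=Q_1^*$ of units occurs. So the center is saturated at all points over $t_1$ if and only if $P_1\to Q_1'$ is saturated for each chart. By Lemma \ref{L:fin}(a), this is a finite set of conditions of the kind considered in \ref{V:term}. We impose them and take the nondegenerate part.
\end{proof}

\begin{voi}\label{V:tr}
{\it The transform.} Suppose that the center is saturated. Let $R\subset\cO_Y[s,s^{-1}]$ be the subalgebra generated by all $J^{n/N}s^{-n}$, $n\in\bZ$, and by the monomials $u^qs^{-n}$ with $q-n\varepsilon$ in the Rees monoid. We grade it by $\deg s=-1$. Put $B=\Spec_Y R$, with the logarithmic structure generated by these monomials. The {\it vertex} of $B$ is the zero set of the elements of positive degree. The {\it transform} of $Y$ is
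$$Y'=[(B\setminus\text{vertex})/\bG_m].$$

Let $V$ be a chart at $y\in W$ as in \ref{D:mc}, and put $Q'=Q'_y$. Then
$$(1)\qquad B|_V=V\times_{\bA_Q\times\bA^k}(\bA_{Q'}\times\bA^k),\qquad x_i=s^{Nw_i}x_i',\quad s=u^\varepsilon,$$
where the $x_i'$ are the coordinates of the last factor. Indeed, the right hand side is smooth over $M_{Q'}\times\bA^k$. So it is weakly semistable over $T$, and hence nondegenerate. Its structure sheaf therefore embeds in its localization at $s$, which is $\cO_V[s,s^{-1}]$. The image is generated by the $x_i'$ and by $Q'$, so it is $R$ by (2) of \ref{D:mc}. At the points of $V\setminus W$ the function $s$ is invertible on both sides, so the logarithmic structures agree everywhere.

It follows from (1) that $R$ is a finitely generated $\cO_Y$-algebra with $R_0=\cO_Y$, and that $Y'$ is the stack-theoretic Proj of its nonnegative part. Thus $Y'\to Y$ is a proper morphism of log stacks, and an isomorphism outside $W$. Moreover, $Y'$ is weakly semistable over $T$, of the same relative dimension as $Y$. Formula (1) also shows that the transform commutes with any base change $T_1\to T$ with $T_1$ nondegenerate.
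\end{voi}

\section{The coefficient ideals}\label{S:CI}

Let $(Y,I)$ be an object over a nondegenerate noetherian log stack $S$. Assume that $\inv\ge w$ everywhere, and let $J$ be the canonical center of weight $w$.

\begin{pro}\label{P:str}
Each $y\in W$ has a chart $V\to\Spec A[Q]$, with a $w$-chain $x$ on $V$, such that $Z=V(x)$ satisfies Lemma \ref{L:small} and
$$J^\lambda=\sum_\beta x^\beta\,C^{\lambda-w\cdot\beta}\,\cO_V,\qquad J^\lambda\cO_Z=C^\lambda\cO_Z$$
for all $\lambda$, where the $C^\lambda=\bigoplus_\alpha c_{\lambda,\alpha}u^{e_\alpha}$ are graded ideals of $A[Q]$. For each $\lambda$, only finitely many distinct ideals $c_{\lambda,\alpha}\subset A$ occur.
\end{pro}

\begin{proof}
Complete $x$ to \'etale coordinates over $M_Q$, and shrink so that Lemma \ref{L:small} holds for $Z$. Derivations of $Z$ lift to derivations of level $k+1$, which have loss $\le0$. So $J^\lambda\cO_Z$ is stable under all derivations. By Lemma \ref{L:desc} it equals $C^\lambda\cO_Z$ for a unique graded ideal $C^\lambda$.

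Let $\widehat\cO$ be the $x$-adic completion of the local ring of $V$ at a point of $Z$. Put $\partial_i=\partial/\partial x_i$ and $\pi=\sum_\beta(-x)^\beta\partial^\beta/\beta!$. This is a ring endomorphism of $\widehat\cO$ which kills the $x_i$ and fixes $A[Q]$. It preserves $J^\lambda\widehat\cO$, since $x_i\in J^{w_i}$ and $\partial_i$ has loss $\le w_i$. As $\pi$ factors through $\cO_Z$, the set $\pi(J^\lambda)$ generates $C^\lambda\widehat\cO$. Hence $C^\lambda\subset J^\lambda\widehat\cO$. Conversely, if $f\in J^\lambda$, then $f=\sum x^\beta\pi(\partial^\beta f)/\beta!$, with $\partial^\beta f\in J^{\lambda-w\cdot\beta}$. This proves the first formula along $Z$. Outside $Z$ both sides are the unit ideal.

Finally, $C^\lambda$ is generated by finitely many of its graded pieces, of degrees $\gamma$ say. Then
$$(1)\qquad c_{\lambda,\alpha}=\sum_{\gamma:\ \alpha-\gamma\in\Lambda}c_{\lambda,\gamma}\,u^{\psi(\alpha-\gamma,\gamma)},$$
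and Lemma \ref{L:fin}(b) applies.
\end{proof}

\begin{Def}
Let $T\to S$ be nondegenerate and let $y\in Y_T$ lie over $t$. For $\lambda\in\{1/N,\dots,1\}$ and a minimal element $e\in\oM_y$, put
$$c(y,\lambda,e)=\{c\in\cO_{T,t}:\ c\,u^e\in J^\lambda\cO_y\}.$$
These ideals, for all $y$ over $t$, together with the unit ideal, are the {\it coefficient ideals} at $t$.
\end{Def}

Fix a chart as in Proposition \ref{P:str}, a morphism $T\to\Spec A$, and $t\in T$. Write $P_t=\oM_t$, let $Q_t=\coprod(e_\alpha+P_t)$ be the pushout of $Q$, and put $c_{\lambda,\alpha}(t)=c_{\lambda,\alpha}\cO_{T,t}$. If $z\in Z_T$ lies over $t$, then $\oM_z=Q_t/F$, where $F$ is the face of monomials invertible at $z$. We call $z$ {\it deep} if $F=Q_t^*$. Deep points exist by Lemma \ref{L:small}.

\begin{lem}\label{L:coef}
Let $e$ be a minimal element of $\oM_z$. Every lifting of $e$ to $Q_t$ is some $e_\alpha$, and
$$c(z,\lambda,e)=\bigcup_{f\in F}c_{\lambda,\alpha+\bar f}(t),$$
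where $\bar f$ is the class of $f$ in $\Gamma$. This union is directed, so it equals one of its terms. If $z$ is deep, every $e_\alpha$ maps to a minimal element $e$, and $c(z,\lambda,e)=c_{\lambda,\alpha}(t)$.
\end{lem}

\begin{proof}
A lifting of $e$ is minimal, because $P_t$ injects into $\oM_z$. In particular $e_\alpha+f=e_{\alpha+\bar f}$ for $f\in F$. By Proposition \ref{P:str}, $cu^{e_\alpha}\in J^\lambda\cO_z$ if and only if $cu^{e_\alpha}\in C^\lambda\cO_{Z_T,z}$. Now $Z_T$ is flat over $M_Q\times_ST$. So this holds if and only if the graded ideal $(C^\lambda\cO_{T,t}[Q]:cu^{e_\alpha})$ of $\cO_{T,t}[Q]$ does not vanish at $z$. That is the case exactly when it contains some $u^f$, $f\in F$. This proves the formula. If $z$ is deep, these $u^f$ are units of $\cO_{T,t}[Q]$.
\end{proof}

\begin{Def}\label{D:mono}
A {\it monomialization} of $J$ over $T$ is a subsheaf $L\subset\oM_T$ satisfying the following conditions at every $t\in T$.

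(E1) The stalk $L_t$ is totally ordered, and the ideals $(u^\ell)$, $\ell\in L_t$, are precisely the non-zero coefficient ideals at $t$.

Since $T$ is nondegenerate, each non-zero coefficient ideal $c$ is then generated by $u^{\ell(c)}$ for a unique $\ell(c)\in L_t$.

(E2) For every $y$ over $t$ and every $\lambda$, the set
$$K_y^\lambda=\bigcup_{e:\ c(y,\lambda,e)\neq0}\bigl(\ell(c(y,\lambda,e))+e+\oM_t\bigr)$$
is an ideal of $\oM_y$.
\end{Def}

\begin{pro}\label{P:rep}
If $L$ is a monomialization, then $J$ and the $K^\lambda$ form a monomial center on $Y_T$. Monomializations, and their monomial centers, pull back under $T_1\to T$. The functor of monomializations is represented by a nondegenerate log stack, proper over $S$.
\end{pro}

\begin{proof}
We work near a point of $S$. By properness, we may assume that $S=\Spec A$ and that $W$ is covered by finitely many charts as in Proposition \ref{P:str}. Let $c_1,\dots,c_m$ be the list of all their ideals $c_{\lambda,\alpha}$, $0<\lambda\le1$. By Lemma \ref{L:coef}, for any $T$ and $t$ the coefficient ideals at $t$ are the unit ideal and the $c_i\cO_{T,t}$.

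(a) {\it Condition} (E1). If $c_i\cO_T$ is zero at $t$, or is generated at $t$ by a monomial lifting a section of $L$, the same holds near $t$. So giving $L$ with (E1) amounts to giving, for each $i$, the following data: a decomposition of $T$ into two open sets, such that $c_i\cO_T=0$ on the first, and a section $\ell_i$ of $\oM_T$ on the second with $c_i\cO_T=(u^{\ell_i})$. The $\ell_i$ must be pairwise comparable at each point.

For a single $i$, such data are represented by $V(c_i)\amalg\mathrm{Bl}_{c_i}S$. Here $V(c_i)$ has the induced logarithmic structure, and on the blowing-up we add a free generator corresponding to the exceptional divisor. Indeed, $u^{\ell_i}$ is a non-zero divisor, so $T$ maps uniquely to the blowing-up. We take the fiber product over $i$, and impose comparability by logarithmic blowings-up.

(b) {\it Condition} (E2). Fix a chart and $\lambda$, and write $\ell_\alpha=\ell(c_{\lambda,\alpha}(t))$ when this ideal is not zero. Put $K_t=\bigcup(\ell_\alpha+e_\alpha+P_t)\subset Q_t$. At a deep point, (E2) says that $K_t$ is an ideal of $Q_t$. Let $\beta$ run through a finite set such that $P$ and the $e_\beta$ generate $Q$. Then $K_t$ is an ideal if and only if
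$$(1)\qquad \ell_\alpha+\psi(\alpha,\beta)\ \ge\ \ell_{\alpha+\beta}\qquad\text{whenever }c_{\lambda,\alpha}(t)\ne0.$$
Note that $c_{\lambda,\alpha}u^{\psi(\alpha,\beta)}\subset c_{\lambda,\alpha+\beta}$. So $\ell_{\alpha+\beta}$ is defined, and it cannot be strictly larger than the left hand side. Thus (1) only asks that the two sides be comparable. By Lemma \ref{L:fin}(b) these are finitely many conditions, independent of $t$. They are imposed by logarithmic blowings-up.

We claim that, if $K_t$ is an ideal, then for every $z\in Z_T$ over $t$ the set $K_z^\lambda$ is the image of $K_t$ in $Q_t/F$. It is contained in the image by Lemma \ref{L:coef}. Conversely, suppose that $\ell_\alpha$ is defined, and write the image of $e_\alpha$ as $e+p$, with $e$ minimal and $p\in P_t$. By Lemma \ref{L:coef}, for a suitable $f\in F$ we have $e_\alpha+f=e_{\alpha'}+p$, where $e_{\alpha'}$ lifts $e$ and $c_{\lambda,\alpha'}(t)=c(z,\lambda,e)$. Since $\ell_\alpha+e_\alpha+f\in K_t$, we get $\ell_\alpha+p\ge\ell_{\alpha'}$. So the image of $\ell_\alpha+e_\alpha$ lies in $K_z^\lambda$, as claimed. Hence (E2) at all points is equivalent to the conditions (1).

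This description is stable under base change. It shows that the functor is represented by the nondegenerate part of a log stack proper over $S$.

(c) {\it The monomial center.} Use formula (1) in the proof of Proposition \ref{P:str}. A non-zero $c_{\lambda,\alpha}(t)$ is principal, so it equals one of the summands there, say the one indexed by $\gamma$. Then $\ell_\gamma+\psi(\alpha-\gamma,\gamma)\ge\ell_\alpha$, and both sides define the same ideal, so they are equal. Thus the finitely many sections $\ell_\gamma+e_\gamma$ generate $K^\lambda$ along $Z_T$, and the corresponding monomials generate the pull-back of $C^\lambda$. Since $J$ is generated in degrees $\le1$, Proposition \ref{P:str} gives (2) of \ref{D:mc}. These generators are compatible with base change.
\end{proof}

\section{Logarithmic equiresolution}\label{S:LE}

\begin{voi}
{\it Steps.} Let $(Y,I)$ be an object over $T$ with $\inv\ge w$ everywhere. A {\it step of weight} $w$ is a monomialization $L$ of the canonical center that also satisfies:

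(E3) The associated monomial center is saturated.

The {\it transform} of $(Y,I)$ is $(Y',I')$, where $Y'$ is as in \ref{V:tr} and $I'$ is the ideal induced by $s^{-N}I\subset R$. It is an object over $T$, and its formation commutes with base change. If $W$ is empty, the only step is $L=\{0\}$, and it changes nothing.
\end{voi}

\begin{pro}\label{P:drop}
We have $\inv(I')>w$ at every point of $V(I')$.
\end{pro}

\begin{proof}
This is clear outside the preimage of $W$. Over $W$, by \ref{V:inv}(iii), we may compute on $B$ minus the vertex. We use (1) of \ref{V:tr}, with $x$ a $w$-chain. Complete $x$ to \'etale coordinates $(x,z)$ over $M_Q$. Then $(x',z)$ are \'etale coordinates of $B$ over $M_{Q'}$.

A derivation of $V$ of level $i$ has the form $\delta=\sum_{l\ge i}a_l\,\partial/\partial x_l+\delta_0$, where $\delta_0$ kills all $x_l$. Extend $\delta_0$ to $B$ so that it kills $s$ and the $x'_l$, and put
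$$\tilde\delta=\sum_{l\ge i}a_l\,s^{N(w_i-w_l)}\,\partial/\partial x_l'+s^{Nw_i}\delta_0.$$
This is a derivation of $B$. It kills $s$ and $x'_1,\dots,x'_{i-1}$, and it equals $s^{Nw_i}\delta$ on $\cO_V$. So, if $g=\delta_1\cdots\delta_rf$ is a word of degree $\lambda$, then
$$s^{-N\lambda}g=\tilde\delta_1\cdots\tilde\delta_r(s^{-N}f)$$
is a word of degree $\lambda$ for $I'$ and $x'$. It follows that $x'$ is a $w$-chain for $I'$.

The common zeros of the elements $s^{-N\lambda}g$ with $\lambda>0$ form the vertex, because the words generate $J$ and every monomial of positive degree in $R$ has a power in the ideal they generate. Hence the filtration of the chain $x'$ is not centered at any point outside the vertex. We conclude by \ref{V:inv}(i).
\end{proof}

\begin{Def}\label{D:eq}
A {\it logarithmic equiresolution} of an object $(Y,I)$ over $T$ is a sequence of steps with non-empty centers
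$$(Y,I)=(Y_0,I_0)\leftarrow(Y_1,I_1)\leftarrow\cdots\leftarrow(Y_r,I_r)$$
such that $I_r=(1)$. Its pull-back under $T_1\to T$ is obtained by pulling back each step and omitting those whose center becomes empty.
\end{Def}

The morphism $Y_r\to Y$ is proper and an isomorphism outside $V(I)$, and $Y_r$ is weakly semistable over $T$. The ideal $I\cO_{Y_r}$ is locally generated by a monomial, namely the product of the powers $s^N$ removed at the various steps.

If the logarithmic structure of $T$ is trivial, (E1) says that every coefficient ideal is zero or the unit ideal, and (E2) and (E3) are automatic. These are the analogues, for our algorithm, of the conditions ${\mathcal E}_j$ of \cite{No}.

\begin{thm}\label{T:id}
Let $(Y,I)$ be an object over a nondegenerate noetherian log stack $S$. The functor of its logarithmic equiresolutions is represented by a nondegenerate log stack $S^{\eq}$, proper over $S$. The morphism $(S^{\eq})^\circ\to S^\circ$ is a monomorphism, bijective on points. If $S_1\to S$ is nondegenerate, then $S_1^{\eq}$ is the nondegenerate part of $S^{\eq}\times_SS_1$.
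\end{thm}

\begin{proof}
Put $S_0=S$ and $(Y_0,I_0)=(Y,I)$. Suppose that we have an object $(Y_j,I_j)$ over a stack $S_j$, with $V(I_j)\neq\emptyset$. Let $w^{(j)}$ be the least value of its invariant. By Proposition \ref{P:rep} and Lemma \ref{L:sat}, the steps of weight $w^{(j)}$ are represented by a nondegenerate $S_{j+1}$, proper over $S_j$. Let $(Y_{j+1},I_{j+1})$ be the transform under the universal step. By Proposition \ref{P:drop}, $w^{(j+1)}>w^{(j)}$. By \ref{V:inv}(iv), we reach $I_r=(1)$. Put $S^{\eq}=S_r$.

Let $T\to S_j$ be given. The pull-back of $(Y_j,I_j)$ has $\inv\ge w^{(j)}$. If the value $w^{(j)}$ is attained, an equiresolution of this pull-back begins with a step of that weight, that is, with a lifting of $T$ to $S_{j+1}$. If it is not attained, there is exactly one lifting, and it changes nothing. By induction, equiresolutions over $T$ correspond to liftings to $S_r$.

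If the logarithmic structure of $T$ is trivial, there is at most one step of a given weight. If moreover $T$ is the spectrum of a field, there is exactly one. This gives the assertion on $(S^{\eq})^\circ$. The last assertion follows from the universal property.
\end{proof}

\section{Families of varieties}\label{S:FV}

\begin{voi}\label{V:loc}
{\it Locally embedded families.} Let $X\to T$ be a proper morphism of log stacks. We say that it is {\it locally embedded} if each point of $X$ has a neighborhood which is a strict closed subscheme $V(I)$ of a weakly semistable $T$-scheme $Y$. We may take all these $Y$ of the same relative dimension $n$, as large as we wish. The pull-back to $T$ of a proper morphism of schemes is an example.

The next lemma shows that the invariant, the set $W$, the steps, and the transform $V(I')$ depend only on $X$, and that changing $n$ merely relabels the weights. The transform is again locally embedded. So we may define a {\it logarithmic equiresolution} of $X$ as a sequence of steps with non-empty centers
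$$X=X_0\leftarrow X_1\leftarrow\cdots\leftarrow X_r=\emptyset.$$
The proofs of \ref{L:sat}, \ref{P:rep} and \ref{T:id} use only the properness of $W$ and finitely many charts covering it. Hence Theorem \ref{T:id} holds for $X$.
\end{voi}

\begin{lem}
(a) Two local embeddings of relative dimension $n$ at a point of $X$ are locally isomorphic over $T$, by an isomorphism inducing the identity of the log scheme $X$.

(b) Given a step, the induced isomorphism of the transforms $V(I')$ does not depend on the isomorphism chosen in (a).

(c) Replacing $(Y,I)$ by $(Y\times\bA^1,I+(z))$ replaces each invariant $w$ by $(1,w)$. It does not change the coefficient ideals, the steps, or $V(I')$.
\end{lem}

\begin{proof}
(a) Choose a lifting $Q\to\cM_X$ compatible with one of $P$. Since $\Gamma$ is free, it lifts to charts of both ambient schemes $Y^{(1)}$ and $Y^{(2)}$. Thus $X$ is embedded in two smooth $M_Q$-schemes of the same relative dimension $m$. Choose functions on $X$ whose differentials form a basis of $\Omega_{X/M_Q}$ at the point, and lift them to $Y^{(i)}$. Complete them to \'etale coordinates by elements of the ideal of $X$. Then $Y^{(1)}\times_{M_Q\times\bA^m}Y^{(2)}$ is \'etale over both factors. Near the diagonal copy of $X$, it is the required isomorphism.

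(b) Let $\phi$ be an automorphism of the localization of $Y$ that induces the identity of $X$. It preserves $J$ and the $K^\lambda$. For $g\in J^{l/N}$ with $l\le N$, we have $\phi(g)-g\in I$. Hence
$$(\phi(g)-g)s^{-l}=s^{N-l}\cdot s^{-N}(\phi(g)-g)\in s^{-N}IR.$$
Moreover, $\phi$ multiplies each monomial by an element of $1+I$. The elements $gs^{-l}$ and the monomials generate $R$. So $\phi$ acts trivially on $R/s^{-N}IR$ and on its logarithmic structure.

(c) If $x$ is a $w$-chain, then $(z,x)$ is a $(1,w)$-chain. The new center is generated by $J$ and by $z$ in degree $1$. So $N$ and the coefficient ideals are unchanged. The new $B$ is $B\times\bA^1$, with coordinate $z'=s^{-N}z$, and the new transform of the ideal is $I'+(z')$.
\end{proof}

\begin{voi}\label{V:H}
{\it The family $H$.} Let $X\to S$ be a proper representable morphism, with $S$ a noetherian scheme, and with trivial logarithmic structures. Fix $d$, and let $X^{\sm}$ be the open set where $X/S$ is smooth of relative dimension $d$. Take $n>d$, and put $w_*=(1,\dots,1)$, of length $n-d$. Along $X^{\sm}$ the ideal $I$ is generated by $n-d$ independent functions. They form a $w_*$-chain, so there $\inv=w_*$ and $J^1=I$.

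Consider an equiresolution of $X_T$. Let $X_j$ be the family on which the step of weight $w_*$ is performed. Let $H\subset X_j$ be the set of points of its center $W$ at which $K^1$ is empty. (If this step does not occur, $H=\emptyset$.) The set $H$ is closed in $W$. The members $x_i$ of a $w_*$-chain belong to $I_j$. So, near a point of $H$,
$$I_j\subset J^1=(x_1,\dots,x_{n-d})\subset I_j.$$
Hence $H$ is open and closed in $X_j$, and it is proper and weakly semistable over $T$, of relative dimension $d$. Its formation commutes with base change.

The earlier steps have weights $<w_*$, so their centers do not meet $X^{\sm}_T$. Also $K^1$ is empty along $X_T^{\sm}$. Therefore $H\to X_T$ is an isomorphism of log stacks over $X_T^{\sm}$.
\end{voi}

\begin{voi}\label{V:prova}
{\it Proof of Theorem \ref{T:eq}.} Representability and the first assertion of (i) follow from Theorem \ref{T:id} and \ref{V:loc}. Suppose that $X=X^{\sm}$ is not empty. Over any $T$, the first step has weight $w_*$, and the coefficient ideals at points of $X$ are zero. So the only monomialization is $L=\{0\}$. It is saturated, and the transform of $X$ is empty. Thus there is exactly one equiresolution, and $S^{\eq}=S$. This completes (i).

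For (ii), take $H$ over $T=S^{\eq}$. It is proper and flat with reduced fibers. So the connected components of its fibers form a finite \'etale $T$-stack $\pi_0$. The set $X^{\sm}$ is dense in the fibers of $X$. Hence a connected component of $H_t$ meets $X^{\sm}$ if and only if its image in $X_t$ has dimension $d$. The first condition is open on $\pi_0$, by flatness. The second is closed, by semicontinuity of fiber dimension applied to the image of $H$ in $X\times_S\pi_0$. So these components form an open and closed substack $X^\natural\subset H$. For $t\in T^\circ$ the fiber $H_t$ is toroidal, so its connected components are irreducible. Therefore $X^\natural_t\to X_t$ is birational. \qed
\end{voi}

\begin{exa}
Let $S$ be a smooth curve with parameter $a$, and let $X\to S$ be a family of curves whose only non-smooth point is given by $xy=a$. There $w=(1/2,1/2)$, and the only coefficient ideal other than $(1)$ is $(a)$. Condition (E1) is represented by the disjoint union of the point $a=0$ and of $S$, the latter with a generator $\ell$ such that $u^\ell=a$. On the second part, $Q'$ is generated by $\varepsilon$ and $\ell-2\varepsilon$, and (E3) asks that $\ell$ be divisible by $2$. So $S^{\eq}$ is the disjoint union of a point and of the square root stack of $S$ at $a=0$. Over the point, $X^\natural$ is the normalization of the nodal curve. Over the root stack, it is a nodal family in which a conic has been inserted at the node. In particular, our models need not be minimal.
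\end{exa}

\section{Semistable reduction}\label{S:SS}

The family $H$ is a family of orbifolds with toroidal singularities. We now explain how to make it either representable or semistable.

\begin{voi}\label{V:inertia}
{\it Toric inertia.} Let $Z\to T$ be a morphism of log stacks, and let $\Delta_z$ be the group of automorphisms of a point $z$ over $T$. Suppose that $\Delta_z$ acts trivially on $\oM_z$. Then it acts by a character $\chi(q)$ on the fiber of the line bundle attached to $q\in\oM_z^{\gp}$, and $\chi(q)$ is trivial if $q$ comes from $T$. We say that $Z$ has {\it toric inertia} if, for all $z$, the action on $\oM_z$ is trivial and the $\chi(q)$ have no common kernel. Then $\Delta_z$ is abelian, and $\chi$ maps onto its character group.

This property is preserved by the transforms of \ref{V:tr}. Indeed, an automorphism of a point of the transform is a pair $(g,\zeta)\in\Delta_z\times\bG_m$. It acts trivially on the Rees monoid. The old monomials detect $g$, and the monomial $s$ detects $\zeta$. The same argument applies to $V(I')$. Hence $H$ has toric inertia.
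\end{voi}

\begin{pro}\label{P:des}
Let $T$ be nondegenerate, and let $Z\to T$ be proper and weakly semistable, of relative dimension $d$, with toric inertia. Then there are a canonical nondegenerate $T^+$, proper over $T$ and isomorphic to $T$ over $T^\circ$, and a canonical proper morphism $Z^+\to Z\times_TT^+$, such that the relative coarse space of $Z^+$ over $T^+$ is weakly semistable. The morphism $Z^+\to Z\times_TT^+$ is an isomorphism wherever $Z\to T$ is representable. The construction commutes with base change, up to taking nondegenerate parts.
\end{pro}

\begin{proof}
Let $m(z)\le d$ be the number of nontrivial characters of $\Delta_z$ on the logarithmic cotangent space at $z$, counted with multiplicity. We work locally on $T$. Near $z$, write $Z=[V/\Delta]$, with $\Delta=\Delta_z$. The group $1+\fm_z$ is uniquely divisible, so we may choose a chart consisting of $\Delta$-eigenvectors. We may also choose \'etale coordinates $z_i$ over $M_Q$ which are eigenvectors. Say that $z_1,\dots,z_m$ have nontrivial characters $\chi_1,\dots,\chi_m$, and that the others are invariant; then $m=m(z)$. After shrinking, the equivariant \'etale map $V\to M_Q\times\bA^l$ preserves stabilizers. So it is the pull-back of an \'etale map between the quotients by $\Delta$.

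Let $K\subset Q$ be the ideal generated by the $q$ with $\chi(q)\in\{\chi_1,\dots,\chi_m\}$, and put $J=(z_1,\dots,z_m)+K\cO_V$. Let $z'\in V$, and let $F$ be the face of monomials invertible at $z'$. The stabilizer of $z'$ is the common kernel of $\chi(F)$ and of the $\chi_i$ with $z_i(z')\ne0$. Note that $\chi(F)$ is a subgroup of the character group. Hence $m(z')\le m$, with equality if and only if $z'\in V(J)$.

At a point $z'\in V(J)$, the restrictions of the $\chi_i$ are the nontrivial characters of $\Delta_{z'}$ on the logarithmic cotangent space. The stalk of $K$ is generated by the monomials having one of these characters, since such a monomial lies in $K$ after adding an element of $F$. The stalk of $J$ is generated by all eigenfunctions having one of these characters, since modulo $z_1,\dots,z_m$ the local ring is generated by monomials over its invariants. So $J$ and $K$ do not depend on the choices, and they commute with base change.

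Suppose that $m\ge1$ and $m(z)\le m$ everywhere. Then the powers of $J$, together with $K$, define a monomial center of type $(1,\dots,1)$, supported where $m(z)=m$. Make it saturated by Lemma \ref{L:sat}, and take the transform. On $B$, the logarithmic differentials have a basis of eigenvectors for $\Delta\times\bG_m$. Only the $dz_i'$, $i\le m$, have nontrivial characters. At a point outside the vertex, either some $z_i'$ is invertible, or some $u^qs^{-1}$ with $\chi(q)=\chi_i$ is. In both cases the character of $z_i'$ is trivial on the stabilizer. So the maximum of the function $m$ drops. We do this for $m=d,d-1,\dots,1$, and obtain $T^+$ and $Z^+$.

Now $m(z)=0$ everywhere. The relative coarse space of $Z^+$ exists and commutes with base change \cite[\S3]{AOV}. It is locally \'etale over $M_{Q_0}\times\bA^l$, where $Q_0=Q\cap\ker\chi$. Give it the logarithmic structure consisting of the invariant monomials, for which $Q_0$ is a chart. The monoid $Q_0$ is the union of the $e_\alpha+P$, for $\alpha\in\Lambda$ in a subgroup of finite index of $\Gamma$. So $P\to Q_0$ is saturated, and the coarse space is weakly semistable.
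\end{proof}

\begin{pro}\label{P:bar}
Let $Z\to T$ be proper and weakly semistable. There are canonical proper morphisms of log stacks $T''\to T$ and $Z''\to Z\times_TT''$ such that $Z''\to T''$ is semistable. The first is an isomorphism over $T^\circ$, and the second is an isomorphism wherever $Z\to T$ is strict. The construction commutes with strict base change.
\end{pro}

\begin{proof}
Let $t\in T$. For a face $\tau$ of $\sigma_{\oM_t}$, let $b_\tau$ be the sum of the primitive vectors of its rays. Let $\rho$ be a face of $\sigma_{\oM_z}$, for a point $z$ over $t$, and let $\tau$ be its image. Let $b_\rho$ be the average of the vertices of the polyhedron of points of $\rho$ over $b_\tau$, plus the sum of the primitive vectors of the rays of $\rho$ mapping to $0$. Then $b_\rho$ is in the relative interior of $\rho$, and it maps to $b_\tau$. Let $d_\tau$ be the least positive integer such that $d_\tau b_\rho$ is a lattice vector for all $\rho$ with image $\tau$. Put $v_\tau=d_\tau b_\tau$ and $v_\rho=d_\tau b_\rho$.

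By properness and Lemma \ref{L:small}, the cones over a point $t'$ near $t$ are exactly those faces of the cones over $t$ whose image is the cone of $t'$. Hence the vectors $v_\tau$ and $v_\rho$ are compatible with generization.

Subdivide all cones barycentrically, using these vectors as the marked generators of the rays. A compatible system of such simplicial stacky fans defines a proper, logarithmically \'etale morphism from a log stack with free monoids. Locally it is the pull-back of the corresponding toric stack. It represents the morphisms under which the lattice points of each cone go into the monoid generated by the marked vectors of one simplex (compare \cite{Mo}). We obtain $T''\to T$ and $Z''\to Z$.

A flag of faces $\rho$ maps onto a flag of faces $\tau$, and each $v_\rho$ maps to $v_\tau$ or to $0$. So $Z''$ maps to $T''$. This morphism is logarithmically smooth. On monoids, it sends the generators to sums of generators over disjoint non-empty sets. Thus it is semistable. Where $Z\to T$ is strict, we have $\rho=\tau$ and $v_\rho=v_\tau$.
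\end{proof}

Applied to $X^\natural$ over $(S^{\eq})^\circ$, this proposition gives a smooth family of orbifolds, that is, a simultaneous resolution of the fibers over the equiresolution strata.

\begin{voi}
{\it Proof of Theorem \ref{T:ss}.} Assume first that $S$ is a noetherian scheme. The results of section \ref{S:FV} apply to algebraic spaces $X$, as they use only \'etale local embeddings. Let $H\to S^{\eq}$ be as in \ref{V:H}. By \ref{V:prova}, $S^{\eq}\to S$ is an isomorphism over $U$. Apply Proposition \ref{P:des} to $H$, and obtain $H^+\to(S^{\eq})^+$. Let $S'$ be the schematic closure of $U$ in $(S^{\eq})^+$, and let $X'$ be the restriction to $S'$ of the relative coarse space of $H^+$. Since $X\to S$ is representable, $X'$ maps to $X\times_SS'$. Assertions (i) and (ii) follow from \ref{V:H} and Proposition \ref{P:des}.

Let $S_1\to S$ be a morphism of noetherian schemes. It is strict. By Theorem \ref{T:id} and Proposition \ref{P:des}, $(S_1^{\eq})^+$ is the nondegenerate part of $(S^{\eq})^+\times_SS_1$, and its family is obtained by pull-back. This nondegenerate part is a closed substack containing $U_1$, and so is $S'\times_SS_1$. Hence $U_1$ has the same closure in both. This is (iii).

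For the semistable version, apply Proposition \ref{P:bar} to $X'\to S'$, and pass again to the closure of $U$. Properties (i)--(iii) persist.

If $S_1\to S$ is flat, then $U_1$ is schematically dense in $S'\times_SS_1$. So the construction commutes with flat base change. The isomorphisms involved come from universal properties, so they are transitive. The construction therefore descends to any locally noetherian algebraic stack $S$. Properties (i)--(iii) may be checked on smooth covers. \qed
\end{voi}

\begin{voi}
{\it Proof of Corollary \ref{C:hilb}.} For (a), apply Theorem \ref{T:ss} to the universal family over the quotient stack of the Hilbert scheme by $\mathrm{PGL}_{m+1}$, and pull back to the Hilbert scheme. For (b), apply it to the universal family over the stack of stable varieties of the given dimension and volume. This is a proper Deligne--Mumford stack \cite{Kol}, in which the canonically polarized manifolds form an open substack. \qed
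\end{voi}

\section{Appendix: two lemmas on charts}

Let $Z\to T$ be weakly semistable, with a chart $\rho:Z\to M_Q$ at a point $z$ over $t$, where $T=\Spec A$. We use the notation of \ref{V:ws}.

\begin{lem}\label{L:small}
After replacing $T$ by a neighborhood of $t$, and $Z$ by a Zariski open neighborhood of $z$, the smooth morphism
$$a:Z\times G\to M_Q,\qquad(z',g)\mapsto g\,\rho(z'),$$
is surjective with geometrically connected fibers. In particular, after any base change, every face of the pushout of $Q$ that meets the monoid of the base only in $0$ is the face of invertible monomials at some point of the corresponding fiber of $Z$.
\end{lem}

\begin{proof}
For a face $F$ of $Q$, let $T_F\subset T$, $M_F\subset M_Q$ and $Z_F\subset Z$ be defined by the vanishing of the monomials outside $F$. Then $z\in Z_F$. The ring of $M_F$ is free over that of $T_F$, with basis the $u^{e_\alpha}$ such that $e_\alpha\in F$. Since $e_{n\alpha}=ne_\alpha$, its geometric fibers are reduced, and these $\alpha$ are all the points of $\Gamma$ in a certain cone. Let $t'$ be a point at which the invertible elements of $P$ are exactly those of $F\cap P$. The fiber of $M_F$ over $t'$ is then a normal toric variety. The torus $G$ acts transitively on its open orbit, with connected stabilizer. Every point of $M_Q$ lies in one of these open orbits.

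The morphism $Z_F\to T_F$ is flat with geometrically reduced fibers. By \cite[Th.~2.5.2]{Ro}, the connected components of the fibers of such a morphism of finite presentation form an \'etale algebraic space over the base. After shrinking $T$, the component of $z$ extends to a section of this space, which is an open immersion. Its preimage is an open set $Z_F^0\subset Z_F$ with geometrically connected fibers. Over a point $t'$ as above, the fiber of $Z_F^0$ is normal, hence irreducible.

Remove from $Z$ the closed sets $Z_F\setminus Z_F^0$, for all $F$. Flat morphisms are open, so we may shrink $T$ to make each $Z_F\to T_F$ surjective again. Now the preimage in $Z$ of each orbit in a geometric fiber is non-empty and irreducible. A fiber of $a$ is a torsor over such a preimage, under the stabilizer of the point. Hence it is non-empty and connected.
\end{proof}

\begin{lem}\label{L:desc}
Suppose that $Z$ satisfies Lemma \ref{L:small}. Then every ideal ${\mathfrak a}\subset\cO_Z$ which is stable under all derivations is generated by a unique graded ideal of $A[Q]$.
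\end{lem}

\begin{proof}
Let ${\mathfrak b}$ be the pull-back of ${\mathfrak a}$ to $Z\times G$. A derivation $\delta$ of $Z$ has a unique extension to $Z\times G$ killing $a^*A[Q]$: it sends the character $g^\gamma$ of $G$ to $-\delta(\log u^\gamma)g^\gamma$. These extensions generate the tangent sheaf of $a$, and they preserve ${\mathfrak b}$.

We claim that ${\mathfrak b}=a^*C$ for an ideal $C$. Such a $C$ is unique, by faithful flatness. So we may work locally on $M_Q$, and assume that $a$ has a section $\sigma$. Put $C=\sigma^*{\mathfrak b}$. By Taylor's formula, as in the proof of Proposition \ref{P:str}, ${\mathfrak b}$ and $a^*C$ agree in the completion along $\sigma$. So the ideal $({\mathfrak b}:a^*C)\cap(a^*C:{\mathfrak b})$ is the unit ideal along $\sigma$. It is also stable under the tangent sheaf of $a$. On a smooth connected variety of characteristic zero, an ideal stable under all vector fields is zero or the unit ideal. Applying this to the geometric fibers of $a$, we see that our ideal is the unit ideal everywhere. This proves the claim.

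Let $G$ act on the second factor of $Z\times G$. Then $a$ is equivariant and ${\mathfrak b}$ is invariant. So $C$ is invariant, that is, graded. Restricting to $Z\times\{1\}$ gives ${\mathfrak a}=C\cO_Z$. Conversely, if a graded ideal $C$ generates ${\mathfrak a}$, then $a^*C={\mathfrak b}$, which gives uniqueness.
\end{proof}

\end{document}
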